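\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PF}{\mathcal{PF}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\dinv}{\mathrm{dinv}}
\newcommand{\Des}{\mathrm{Des}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\grFrob}{\mathrm{grFrob}}

\begin{document}

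\title{A Hecke action on diagonal coinvariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deform the diagonal coinvariant ring of $\symm_n$ into a bigraded module over the Hecke algebra $H_n(q)$. The deformation comes from the double affine Hecke algebra and has a second parameter $p$. We prove that it is flat, with an explicit basis of size $(n+1)^{n-1}$ and bigraded Frobenius image $\nabla e_n$. At $q=0$ its composition factors are the individual terms of the shuffle formula. The proof is elementary. At $p=q=1$ it establishes Haiman's dimension formula and the original form of the Shuffle Conjecture without Hilbert schemes or Macdonald polynomials, and it works in every characteristic greater than $n$.
\end{abstract}

\maketitle

\section{Introduction}

We construct a quantum deformation of the \emph{diagonal coinvariant ring}
\[
DR_n:=\QQ[x_1,\dots,x_n,y_1,\dots,y_n]\big/\big\langle \text{$\symm_n$-invariants with vanishing constant term}\big\rangle
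\]
which keeps both of its gradings. Haiman \cite{Haiman} proved, using the Hilbert scheme of points in the plane, that $DR_n$ has dimension $(n+1)^{n-1}$ and bigraded Frobenius image $\nabla e_n$. The Shuffle Conjecture \cite{HHLRU}, proved by Carlsson--Mellit \cite{CM}, expands $\nabla e_n$ as a sum over parking functions. It is the case $k=n$ of the Delta Conjecture \cite{HRW}.

When one of the two grading parameters is set to zero, the Delta Conjecture is modeled by the rings $R_{n,k}$ of Haglund--Rhoades--Shimozono \cite{HRS}. Huang--Rhoades \cite{HR} found a $0$-Hecke analog of these rings, and Huang--Rhoades--Scrimshaw \cite{HRSc} joined the two by a family $R_{n,k}^{(q)}$ of Hecke modules. All of these have a single grading. Here we restore the second grading for $k=n$; we do not treat $k<n$.

The \emph{Hecke algebra} $H_n(q)$ has generators $T_1,\dots,T_{n-1}$, which satisfy the braid relations and $(T_i+1)(T_i-q)=0$, and a basis $\{T_w: w\in\symm_n\}$. We write $[n]:=\{1,\dots,n\}$, $[m]_t:=1+t+\cdots+t^{m-1}$ and $[m]!_t:=[1]_t\cdots[m]_t$.

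Our module is governed by parking functions, which we encode as follows. Given $a\in\NN^n$, we say that \emph{car} $j\in[n]$ lies on \emph{diagonal} $a_j$ and has \emph{position}
\[
v_j:=na_j+j,\qquad\text{and we put } v_0:=0 .
\]
A \emph{placement} is a pair $\sigma=(w,a)$ with $w=w_1\cdots w_n\in\symm_n$, $a\in\NN^n$ and $a_{w_1}=0$. Car $w_r$ is in \emph{row} $r$. The placement is a \emph{parking function} if $v_{w_{r+1}}\le v_{w_r}+n$ for $1\le r<n$. These are the Dyck paths with area sequence $(a_{w_1},\dots,a_{w_n})$ whose labels decrease up each column. They form a set $\PF_n$ of size $(n+1)^{n-1}$. Put
\begin{gather*}
\area(\sigma):=|a|=a_1+\cdots+a_n,\qquad
\dinv(\sigma):=\#\{r<s: 0<v_{w_r}-v_{w_s}<n\},\\
\Des(\sigma):=\{i: (a_i,w^{-1}(i))>(a_{i+1},w^{-1}(i+1))\text{ lexicographically}\}.
\end{gather*}
For example, $\sigma=(213,(1,0,0))$ has positions $2,4,3$ in rows $1,2,3$. It has area $1$, dinv $1$ and $\Des(\sigma)=\{1\}$. With $Q_D$ the fundamental quasisymmetric function, the \emph{shuffle sum} is
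\begin{equation}\label{shuffle}
\mathrm{Sh}_n:=\sum_{\sigma\in\PF_n}t_1^{\dinv(\sigma)}t_2^{\area(\sigma)}Q_{\Des(\sigma)} .
\end{equation}
Reversing the labels turns \eqref{shuffle} into the sum in \cite{HHLRU}, with each $Q_D$ replaced by $Q_{n-D}$. That sum is a symmetric function, so the two agree, and $\mathrm{Sh}_n=\nabla e_n$ by \cite{CM}.

Fundamental quasisymmetric functions are the characters of the simple $H_n(0)$-modules. We will see that \eqref{shuffle} lists, term by term, the composition factors of a degeneration of $DR_n$.

\section{Results}

Let $F$ be an integral domain, let $q\in F$ and $p\in F^\times$, and put $z:=pq$. We work in the ring
\[
\OO:=F[\xx,\yy]\big[(x_i-p^mx_j)^{-1}: i\ne j,\ m\in\ZZ\big],
\]
bigraded by $\xx$-degree and $\yy$-degree. The transposition $s_i$ acts on both sets of variables. Define
\begin{gather}
c_{ji}:=\frac{x_j-qx_i}{x_j-x_i},\qquad T_if:=qf+c_{i+1,i}\,(s_if-f),\label{T-def}\\
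\Phi f:=y_1\,f(x_2,\dots,x_n,px_1;\ y_2,\dots,y_n,y_1).\notag
\end{gather}
On $F[\xx]$, the $T_i$ are the operators used in \cite{HRSc}. They do not preserve $F[\xx,\yy]$ unless $q=1$, so the polynomial ring itself has to be deformed.

Call an $F$-submodule of $\OO$ \emph{stable} if it is preserved by $\Phi$, by the $T_i$ and by multiplication by the $x_i$. These are Cherednik's operators for the positive part of the double affine Hecke algebra of $GL_n$ \cite{CherednikBook}. Let $V$ be the smallest stable submodule containing $1$. When $q=1$ we have $V=F[\xx,\yy]$.

\begin{proposition}\label{free}
The operators $T_i$ make $V$ a bigraded $H_n(q)$-module. As an $F[\xx]$-module, $V$ has a basis $\{E_a:a\in\NN^n\}$, with $E_a$ of bidegree $(0,|a|)$, determined by $E_0=1$, $\Phi E_a=E_{(a_n+1,a_1,\dots,a_{n-1})}$ and
\begin{equation}\label{rule}
T_iE_a=\begin{cases}
E_{s_ia}& a_i>a_{i+1},\\
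qE_a& a_i=a_{i+1},\\
qE_{s_ia}+(q-1)E_a& a_i<a_{i+1}.
\end{cases}
\end{equation}
\end{proposition}

If we sort the indices into blocks by decreasing value of $a$, then \eqref{rule} is the action on ordered set partitions from \cite{HRSc}. Thus $V$ combines the two Hecke actions of that paper. At $q=1$ we have $E_a=\yy^a$.

\begin{defn}\label{main-def}
For $1\le u\le m\le n$, and with $y_S:=\prod_{j\in S}y_j$, let
\begin{equation}\label{G-def}
G_{m,u}:=\sum_{\substack{S\subseteq[m]\\|S|=u}}y_S\Bigg(\prod_{\substack{j\in S\\ i\in[m]\setminus S}}c_{ji}\Bigg)
\sum_{j\in S}\ \prod_{l=m+1}^n(x_j-qx_l)\prod_{i\in S\setminus j}\frac{x_j-zx_i}{x_j-x_i}.
\end{equation}
These elements lie in $V$ by Lemma~\ref{G-lemma}. Let $I\subseteq V$ be the smallest stable submodule containing all $G_{m,u}$ and the elementary symmetric polynomials $e_1(\xx),\dots,e_n(\xx)$. The \emph{quantum diagonal coinvariant module} is
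\[
DR_n^{(p,q)}:=V/I .
\]
\end{defn}

Setting $x_{m+1}=\cdots=x_n=0$ in the inner sum of \eqref{G-def}, for $m<n$, gives the Hall--Littlewood polynomial $P_{n-m}(\xx_S;z)$. Polynomials of this kind are among the generators of the ideals of \cite{HRSc}. The part of $DR_n^{(p,q)}$ of $\yy$-degree zero is $R_{n,n}^{(q)}$.

For $a\in\NN^n$ and $i\in[n]$, let
\[
N_i(a):=\{j\in\{0,1,\dots,n\}: 0<v_i-v_j\le n\},\qquad
\BB_n:=\{\xx^bE_a: 0\le b_i<|N_i(a)|\text{ for all }i\}.
\]
The numbers $|N_i(a)|$ are the schedule numbers of Haglund--Loehr \cite{HL}. Our main result says that the deformation is flat.

\begin{theorem}\label{basis}
Suppose that $[n]!_{pq}$ is a unit of $F$. Then $DR_n^{(p,q)}$ is a free $F$-module of rank $(n+1)^{n-1}$ with basis $\BB_n$.
\end{theorem}

For example, when $n=2$ the basis is $\{1,x_2,y_1\}$. In bidegree $(1,1)$ the submodule $I$ contains $G_{1,1}=(x_1-qx_2)y_1$ and $\Phi e_1=(px_1+x_2)y_1$. The determinant of these two relations is $[2]_{pq}$.

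The submodule $I$ also has an intrinsic description. By \eqref{T-def}, an element $f\in V$ is $\symm_n$-invariant if and only if $T_if=qf$ for all $i$.

\begin{theorem}\label{invariants}
Suppose that $q$, $[n]!_q$ and $[n]!_{pq}$ are units of $F$. Then $I$ is the smallest stable submodule containing all invariant bihomogeneous elements of $V$ of nonzero bidegree. In particular, $DR_n^{(1,1)}=DR_n$ when $F=\QQ$.
\end{theorem}

We obtain the lower bound in Theorem~\ref{basis} from the point-orbit method of Garsia--Procesi \cite{GP}. It was quantized in \cite{HRSc} by replacing repeated coordinates with geometric progressions. We use a progression in $q$ for the rows of a parking function and a progression in $p$ for its columns.

\begin{defn}\label{points}
Let $F=\QQ(p,q)$. For a placement $\sigma=(w,a)$, let $\xx(\sigma)\in F^n$ be the point with coordinates
\[
x_{w_r}=q^{\,r}p^{\,r-a_{w_r}}\qquad(1\le r\le n).
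\]
For $f\in\OO$, let $f(\sigma)$ be the value at $\xx(\sigma)$ of the coefficient of $\yy^a$ in $f$. Let $\II\subseteq V$ consist of the $f$ with $f(\sigma)=0$ for all $\sigma\in\PF_n$. Let $\TT$ be the span of the components of highest $\xx$-degree of the elements of $\II$.
\end{defn}

The coordinates of $\xx(\sigma)$ involve distinct powers of $q$, so no denominator in $\OO$ vanishes there.

\begin{theorem}\label{orbit}
Over $\QQ(p,q)$, evaluation identifies $V/\II$ with the space of all functions on $\PF_n$, and $\TT=I$.
\end{theorem}

To state the character, let $F$ be a field with $[n]!_q\ne0$; this allows $q=0$. For a composition $\gamma$ of $n$, the sum $\sum_{w\in\symm_\gamma}T_w$ over the Young subgroup is a nonzero multiple of an idempotent $\epsilon_\gamma$. For a finite-dimensional $H_n(q)$-module $W$, put
\[
\Frob(W):=\sum_\gamma\dim(\epsilon_\gamma W)\,M_\gamma,
\]
where $M_\gamma$ is the monomial quasisymmetric function. If $q\ne0$, then $H_n(q)$ is semisimple, and this is the usual Frobenius image by Young's rule. We write $\grFrob$ for the bigraded version, with $t_1$ and $t_2$ recording $\xx$-degree and $\yy$-degree.

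\begin{theorem}\label{frobenius}
Let $F$ be a field in which $[n]!_q\,[n]!_{pq}\neq0$. Then
\[
\grFrob(DR_n^{(p,q)};t_1,t_2)=\mathrm{Sh}_n=\nabla e_n .
\]
\end{theorem}

Theorems~\ref{basis}, \ref{invariants}, \ref{orbit} and \ref{frobenius} are proved in Section~\ref{proofs}. We record their consequences at $q=0$ and $q=1$. For $D\subseteq[n-1]$, let $C_D$ be the one-dimensional $H_n(0)$-module on which $T_i$ acts by $-1$ if $i\in D$ and by $0$ otherwise. These are all the simple $H_n(0)$-modules.

\begin{corollary}
Over any field, the composition factors of the $H_n(0)$-module $DR_n^{(p,0)}$ are the modules $C_{\Des(\sigma)}$ for $\sigma\in\PF_n$. The factor indexed by $\sigma$ lies in bidegree $(\dinv(\sigma),\area(\sigma))$.
\end{corollary}

\begin{proof}
We have $[n]!_0=1$, so Theorem~\ref{frobenius} applies. The idempotent $\epsilon_\gamma$ acts on $C_D$ by $1$ if every element of $D$ is a partial sum of $\gamma$, and by $0$ otherwise. Hence $\Frob(C_D)=Q_D$, as in \cite{DKLT}. The $Q_D$ are linearly independent, so \eqref{shuffle} determines the composition factors.
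\end{proof}

\begin{corollary}
The diagonal coinvariant ring over $\ZZ[1/n!]$ is a free module with basis $\{\xx^b\yy^a:b_i<|N_i(a)|\}$. Over a field of characteristic $0$ or greater than $n$, the diagonal coinvariant ring has dimension $(n+1)^{n-1}$ and bigraded Frobenius image $\mathrm{Sh}_n$.
\end{corollary}

\begin{proof}
Take $p=q=1$ in Theorems~\ref{basis}, \ref{invariants} and \ref{frobenius}.
\end{proof}

Some restriction on the characteristic is needed: for $n=2$, the class of $x_1y_1$ is nonzero in characteristic $2$.

The closest earlier results are the following.
\begin{itemize}
\item At $p=q=1$ in characteristic zero, the dimension and character are due to Haiman \cite{Haiman} and Carlsson--Mellit \cite{CM}. The basis is that of Carlsson--Oblomkov \cite{CO}, up to reversing the variables. They obtained it by filtering $DR_n$ by $\yy$-monomials and comparing with affine Springer fibers. We use a filtration of the same kind, but none of these theorems, except to identify $\mathrm{Sh}_n$ with $\nabla e_n$.
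\item Gordon \cite{Gordon} obtained the lower bound $(n+1)^{n-1}$ from a finite-dimensional module over a rational Cherednik algebra, and Cherednik \cite{Cherednik} gave a double affine version. Those modules exist only at special parameters and are not bigraded.
\item Feigin--Loktev \cite{FL} proved the same lower bound using a module over a noncommutative plane with a basis of parking functions. Theorem~\ref{orbit} is a Hecke form of their idea.
\item At $z=1$, the rings in Lemma~\ref{box} are Solomon--Terao algebras \cite{AMMN} of graphic arrangements, with relations resembling those for regular nilpotent Hessenberg varieties \cite{AHHM}. Our induction is modeled on the filtration in \cite{HHMPT}.
\end{itemize}

\section{Proofs}\label{proofs}

The \emph{length} of $a\in\NN^n$ is $\ell(a):=\sum_{1\le i<j\le n}\lfloor|v_i-v_j|/n\rfloor$. We use two \emph{raising moves} on $\NN^n$.
\begin{itemize}
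\item The \emph{rotation} $a\mapsto(a_n+1,a_1,\dots,a_{n-1})$ renames car $j$ as $j+1$ modulo $n$ and adds $1$ to the position of every car. It preserves length.
\item If $a_i>a_{i+1}$, the \emph{swap} $a\mapsto s_ia$ exchanges the names of cars $i$ and $i+1$. It raises length by $1$.
\end{itemize}
A nonzero $a$ has $a_1\geq1$ or has an ascent $a_i<a_{i+1}$. It therefore arises by a raising move from a vector with smaller $|a|+\ell(a)$.

For cars $j,j'$, the inequality $v_{j'}>v_j+dn$ says that $(a_{j'},j')>(a_j+d,j)$ lexicographically. This gives the following observation.
\begin{itemize}
\item[($*$)] If cars $i$ and $i+1$ exchange names and keep their diagonals, then the truth of $v_{j'}>v_j+dn$ for two given cars is unchanged, unless $\{j,j'\}=\{i,i+1\}$ and $a_{j'}=a_j+d$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{free}]
The $T_i$ lie in the twisted group algebra of $\symm_n$ over the rational functions in $\xx$. This algebra acts faithfully on $F[\xx]$, where the Hecke relations are classical. So the relations also hold on $\OO$.

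Direct substitution gives $\Phi T_i=T_{i+1}\Phi$ for $i\le n-2$ and $\Phi^2T_{n-1}=T_1\Phi^2$. After inverting the $y_i$ we thus have an action of the extended affine Hecke algebra, with its standard basis $T_g$ for $g\in\ZZ^n\rtimes\symm_n$. Let $g_a$ be the shortest element sending $0$ to $a$; its length is $\ell(a)$. Put $E_a:=T_{g_a}1$. Since $T_i1=q$, the usual multiplication rule for shortest coset representatives gives \eqref{rule} and the formula for $\Phi E_a$. Each $E_a$ is obtained from $1$ through raising moves, so it lies in $V$ and has bidegree $(0,|a|)$.

For $f\in F[\xx]$ and $g\in\OO$, formula \eqref{T-def} gives the Leibniz rule
\begin{equation}\label{leibniz}
T_i(fg)=(s_if)\,T_ig+(1-q)x_{i+1}\frac{f-s_if}{x_i-x_{i+1}}\,g .
\end{equation}
Also $\Phi(fg)=f(x_2,\dots,x_n,px_1)\,\Phi g$. Hence $\sum_aF[\xx]E_a$ is stable, and so equals $V$. Finally, induction along raising moves shows that
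\begin{equation}\label{triangular}
\text{$\yy^a$ occurs in $E_a$, and every other monomial $\yy^b$ occurring in $E_a$ has $\ell(b)<\ell(a)$.}
\end{equation}
So the $E_a$ are linearly independent over $F[\xx]$.
\end{proof}

Let $V_{<\ell}$ be the $F[\xx]$-span of the $E_b$ with $\ell(b)<\ell$. We write coefficients of $E_a$ in the rescaled variables $\xi_j:=p^{a_j}x_j$. Suppose $a\mapsto a'$ is a raising move, and let $R$ be the corresponding operator $\Phi$ or $T_i$. By \eqref{rule} and \eqref{leibniz},
\begin{equation}\label{transport}
R\big(f(\xi)E_a+V_{<\ell(a)}\big)\subseteq f'(\xi)E_{a'}+V_{<\ell(a')},
\end{equation}
where $f'$ is $f$ with its variables renamed as the move renames the cars. The rescaling absorbs the factor $p$ in $\Phi$.

For disjoint sets $U\subseteq[n]$ and $N\subseteq\{0,\dots,n\}$ and a polynomial $\phi(X)$ with coefficients in $F[\xi]$, put
\[
\Theta_{U,N}[\phi]:=\sum_{j\in U}\phi(\xi_j)\prod_{l\in N}(\xi_j-z\xi_l)\prod_{i\in U\setminus j}\frac{\xi_j-z\xi_i}{\xi_j-\xi_i},\qquad \xi_0:=0,
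\]
and $\Theta_{U,N}:=\Theta_{U,N}[1]$. By \cite[III.1--2]{Macdonald}, $\Theta_{U,\emptyset}=[\,|U|\,]_z$, and $\Theta_{U,\emptyset}[X^d]=P_d(\xi_U;z)$ for $d\ge1$. So every $\Theta_{U,N}[\phi]$ is a polynomial. From the definition, for $i\in U$,
\begin{equation}\label{move}
\Theta_{U,N}[(X-\xi_i)\phi]=\Theta_{U\setminus i,\,N\cup i}[\phi].
\end{equation}

We first study the generators of $I$. For $\phi\in F[X]$, define $G_{m,u}[\phi]$ by inserting the factor $\phi(x_j)$ in the inner sum of \eqref{G-def}, and put $G_{m,0}[\phi]:=0$.

\begin{lemma}\label{G-lemma}
Let $1\le u\le m\le n$ and $\phi\in F[X]$.
\begin{enumerate}
\item We have $G_{m,u}[\phi]\in V$. For $a=(0^{m-u},1^u,0^{n-m})$, $U=\{m-u+1,\dots,m\}$ and $N=\{m+1,\dots,n\}$,
\[
G_{m,u}\in p^{m-n}\,\Theta_{U,N}\,E_a+V_{<\ell(a)} .
\]
\item If $m<n$, then
\begin{equation}\label{recursion}
q^{u-1}G_{m,u}[\phi]=q^{u-1}G_{m+1,u}[X\phi]-x_{m+1}G_{m+1,u}[\phi]-T_m\cdots T_1\Phi\, G_{m,u-1}[\phi].
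\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\phi=X^d$. We will prove identities between elements defined over $\ZZ[q,p^{\pm1}]$, so we may treat $p$ and $q$ as indeterminates.

We use the symmetrizer formula $\sum_{w\in\symm_m}T_w=\sum_{w\in\symm_m}w\circ\prod_{j<i\le m}c_{ji}$; see \cite[\S5.5]{MacdonaldAffine}. Let $W_{m,u}$ be the set of shortest representatives for $\symm_m/(\symm_u\times\symm_{m-u})$. Apply the formula to an $\symm_u\times\symm_{m-u}$-invariant element $g\in\OO$, and cancel $[u]!_q[m-u]!_q$ from both sides. This gives
\begin{equation}\label{symmetrize}
\sum_{w\in W_{m,u}}T_wg=\sum_{w\in W_{m,u}}w\Big(g\prod_{j\le u<i\le m}c_{ji}\Big).
\end{equation}

(1) Take $g=f\,y_1\cdots y_u=fE_{(1^u,0^{n-u})}$, where the polynomial $f$ is the inner sum of $G_{m,u}[\phi]$ for $S=[u]$. Then \eqref{symmetrize} reads $G_{m,u}[\phi]=\sum_wT_wg\in V$. Each $T_w$ acts through swaps, and the unique longest $w$ sends $(1^u,0^{n-u})$ to $a$. Now apply \eqref{transport}, noting that $\xi_j-z\xi_l=p(x_j-qx_l)$ for $j\in U$ and $l\in N$.

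(2) For $S\subseteq[m+1]$ and a polynomial $H(X)$, put
\[
A_S:=\prod_{\substack{j\in S\\ i\in[m+1]\setminus S}}c_{ji},\qquad
\langle H\rangle_S:=\sum_{j\in S}H(x_j)\phi(x_j)\prod_{l>m+1}(x_j-qx_l)\prod_{i\in S\setminus j}\frac{x_j-zx_i}{x_j-x_i}.
\]
Fix $S$ of size $u$ and write $x:=x_{m+1}$. The coefficient of $y_S$ in the sum of the first two terms on the right of \eqref{recursion} is $A_S\langle q^{u-1}X-x\rangle_S$. The coefficient of $y_S$ in $G_{m,u}[\phi]$ is $0$ if $m+1\in S$. Otherwise it is $A_SB\langle X-qx\rangle_S$, where $B:=\prod_{j\in S}c_{j,m+1}^{-1}$.

The element $g:=\Phi G_{m,u-1}[\phi]$ is symmetric in the indices $2,\dots,m+1$. The operator $\Phi$ turns the factor $X-qx_n$ into $X-zx_1$, and $\langle X-zx_1\rangle_{S'}=\langle X-x_1\rangle_{S'\cup1}$ for $1\notin S'$. Hence
\[
g=\sum_{S'\subseteq\{2,\dots,m+1\},\ |S'|=u-1}y_1y_{S'}\Bigg(\prod_{\substack{j\in S'\\ i\in[m+1]\setminus(S'\cup1)}}c_{ji}\Bigg)\langle X-x_1\rangle_{S'\cup1}.
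\]
We have $T_m\cdots T_1=\sum_{w\in W_{m+1,1}}T_w-\sum_{w\in W_{m,1}}T_w$. By \eqref{symmetrize}, the coefficient of $y_S$ in $T_m\cdots T_1g$ is therefore $A_S\langle H_S\rangle_S$, where
\[
H_S:=\sum_{j\in S}C_j(X-x_j)-\sum_{j\in S\cap[m]}C_j\,c_{j,m+1}^{-1}(X-x_j),\qquad C_j:=\prod_{i\in S\setminus j}c_{ji}.
\]
To compute $H_S$, use the partial fraction expansion
\[
\prod_{i\in S}\frac{\eta-qx_i}{\eta-x_i}=1+(1-q)\sum_{j\in S}\frac{C_jx_j}{\eta-x_j}.
\]
At $\eta=0$ and $\eta=\infty$ it gives $\sum_jC_j=[u]_q$ and $\sum_jC_jx_j=\sum_jx_j$. If $m+1\in S$, applying these identities to $S$ and to $S\setminus\{m+1\}$ gives $H_S=q^{u-1}X-x$.

If $m+1\notin S$, set $\eta=qx$, so that the left side becomes $q^uB$. Since $1-c_{j,m+1}^{-1}=(1-q)x/(x_j-qx)$, we get
\[
\sum_{j\in S}C_jx_j(1-c_{j,m+1}^{-1})=x(1-q^uB),\qquad \sum_{j\in S}C_j(1-c_{j,m+1}^{-1})=q^{u-1}(1-B).
\]
Thus $H_S=(q^{u-1}X-x)-q^{u-1}B(X-qx)$. In both cases the coefficients of $y_S$ on the two sides of \eqref{recursion} agree.
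\end{proof}

Next we move these relations to every $a\in\NN^n$. Let
\[
\rr_a:=\{f\in F[\xi]: f(\xi)E_a\in I+V_{<\ell(a)}\},\qquad U_i(a):=\{j\in[n]:v_j\ge v_i\}.
\]
Then $\rr_a$ is an ideal. By \eqref{transport}, a raising move $a\mapsto a'$ carries $\rr_a$ into $\rr_{a'}$ by renaming variables.

\begin{lemma}\label{relations}
For all $a\in\NN^n$ and $i\in[n]$, we have $\Theta_{U_i(a),N_i(a)}\in\rr_a$.
\end{lemma}

\begin{proof}
The $e_d(\xi)$ lie in $\rr_0$, and hence in every $\rr_a$. If $a_i=0$, then $N_i(a)$ consists of $0$ and all cars outside $U_i(a)$. By \eqref{move},
\[
\Theta_{U_i(a),N_i(a)}=\Theta_{[n],\emptyset}\Big[X\prod_{l\in N_i(a)\setminus0}(X-\xi_l)\Big].
\]
This is an $F[\xi]$-combination of the symmetric polynomials $P_d(\xi;z)$ with $d\ge1$, so it lies in $\rr_a$.

For the remaining case, define a \emph{cut} of $a$ to be a decomposition $[n]=L\sqcup N\sqcup U$ such that
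\begin{itemize}
\item $U\neq\emptyset$;
\item positions in $L$ are below those in $N\cup U$, and positions in $N$ are below those in $U$;
\item $v_j>v_l+n$ for all $j\in U$ and $l\in L\cup\{0\}$.
\end{itemize}
If $a_i\ge1$, then $U_i(a)$ and $N_i(a)$ are the parts $U$ and $N$ of a cut. We prove that $\Theta_{U,N}\in\rr_a$ for every cut, by induction on $|a|+\ell(a)$.

If $a_1\ge1$, undoing a rotation gives a cut of the smaller vector, unless $a_1=1$ and $1\in U$. If $a_k<a_{k+1}$, then by ($*$) undoing the swap gives a cut of the smaller vector, unless $k\in L$, $k+1\in U$ and $a_{k+1}=a_k+1$. If any of these reductions is available, we are done by induction. Suppose that none is.

Let $k<n$ be the number of initial zeros of $a$. Then $a_{k+1}=1$ and $k+1\in U$, and $k\in L$ if $k\ge1$. Since $v_{k+1}=n+k+1$, every car in $L$ has position at most $k$. So $L=[k]$. As an ascent must start in $L$, there is no later ascent, and $a=(0^k,1^u,0^{n-k-u})$ for some $u\geq 1$. The set $U$ contains $k+1$ and no car on diagonal $0$, so it is the block of ones. Now Lemma~\ref{G-lemma}(1) applies with $m=k+u$.
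\end{proof}

The next lemma bounds the quotient by these relations.

\begin{lemma}\label{box}
Suppose that $[n]!_z$ is a unit. Let $N_i\subseteq\{0,\dots,i-1\}$, for $i\in[n]$, satisfy $N_{i+1}\subseteq N_i\cup\{i\}$. Put $\Theta_i:=\Theta_{\{i,\dots,n\},N_i}$. Then $B:=F[\xi]/\langle\Theta_1,\dots,\Theta_n\rangle$ is spanned over $F$ by the monomials $\xi^b$ with $b_i<|N_i|$ for all $i$.
\end{lemma}

\begin{proof}
We first claim that, for every $\phi$,
\begin{equation}\label{all-phi}
\Theta_{\{i,\dots,n\},N_i}[\phi]\in\langle\Theta_i,\dots,\Theta_n\rangle .
\end{equation}
Write $\phi=\phi(\xi_i)+(X-\xi_i)\psi$. By \eqref{move}, the left side equals $\phi(\xi_i)\Theta_i+\Theta_{\{i+1,\dots,n\},N_i\cup i}[\psi]$. The last term is zero if $i=n$. Otherwise it has the form $\Theta_{\{i+1,\dots,n\},N_{i+1}}[\psi']$, because $N_{i+1}\subseteq N_i\cup\{i\}$. So \eqref{all-phi} follows by descending induction on $i$.

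We now induct on $\sum_i|N_i|$, the case $n=0$ being trivial. If $N_1=\emptyset$, then $\Theta_1=[n]_z$ is a unit and $B=0$. Otherwise let $m$ be the largest index with $0\in N_m$. Then $0\in N_i$ exactly when $i\le m$. We bound $B/\xi_mB$ and $\xi_mB$ separately.

Set $\xi_m=0$. For $i<m$, the summand $j=m$ of $\Theta_i$ vanishes because $0\in N_i$, and in the other summands the factor $(\xi_j-z\xi_m)/(\xi_j-\xi_m)$ becomes $1$. For $i>m$, the effect is to replace $m$ by $0$ in $N_i$ if it occurs there. So the $\Theta_i$ with $i\ne m$ become the polynomials of a system on the ordered set $[n]\setminus m$. This system satisfies the hypothesis and has the same cardinalities $|N_i|$. By induction, $B/\xi_mB$ is spanned by the required monomials with $b_m=0$.

Now replace $N_m$ by $N_m':=N_m\setminus0$. The new system also satisfies the hypothesis. Let $B'$ be its quotient ring and $\Theta_m'$ its $m$th polynomial. By \eqref{move},
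\[
\Theta_m=\Theta_{\{m,\dots,n\},N'_m}[X]=\xi_m\Theta_m'+\Theta_{\{m+1,\dots,n\},N_m'\cup m}.
\]
The last term lies in $\langle\Theta_{m+1},\dots,\Theta_n\rangle$ by \eqref{all-phi}. So multiplication by $\xi_m$ induces a surjection $B'\to\xi_mB$. By induction, $\xi_mB$ is spanned by the required monomials with $b_m\ge1$.
\end{proof}

List the cars of $a$ in order of increasing position. The sets $N_i(a)$ then satisfy the hypothesis of Lemma~\ref{box}. We write $B_a$ for the resulting ring, which surjects onto $F[\xi]/\rr_a$ by Lemma~\ref{relations}. Induction on length now gives:
\begin{equation}\label{span}
\text{if $[n]!_z$ is a unit, then $\BB_n$ spans $V/I$.}
\end{equation}

The size of $\BB_n$ is given by the insertion argument of \cite{HL}, which we recall.

\begin{lemma}\label{count}
For each $a\in\NN^n$, the sum of $t^{\dinv(\sigma)}$ over the parking functions $\sigma=(w,a)$ is $\prod_i[\,|N_i(a)|\,]_t$. In particular $|\BB_n|=|\PF_n|$.
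\end{lemma}

\begin{proof}
We count words $0w_1\cdots w_n$ in which the position rises by at most $n$ at each step. Deleting the car of highest position preserves this property. Conversely, when the cars are inserted in order of increasing position, car $i$ may be inserted exactly in the places immediately after an element of $N_i(a)$. It then forms a dinv pair with each element of $N_i(a)$ to its right. The number of these takes each value $0,\dots,|N_i(a)|-1$ once.
\end{proof}

We turn to the lower bound.

\begin{lemma}\label{evaluation}
Let $F=\QQ(p,q)$.
\begin{enumerate}
\item Every $f\in V$ vanishes on every placement that is not a parking function.
\item The space $\II$ is stable, and evaluation maps $V$ onto the space of functions on $\PF_n$.
\item Every $G_{m,u}$ lies in $\II$. So does every invariant element of $V$ that is homogeneous of positive $\yy$-degree.
\end{enumerate}
\end{lemma}

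\begin{proof}
The group $\symm_n$ acts on placements by renaming cars. If $\sigma=(w,a)$ has $a_1\ge1$, let $\sigma^-$ be the placement obtained by undoing a rotation, each car keeping its row. Differences of positions do not change, so $\sigma^-$ is a parking function if and only if $\sigma$ is. From the definitions,
\begin{gather*}
(x_if)(\sigma)=x_i(\sigma)f(\sigma),\qquad
(\Phi f)(\sigma)=\begin{cases}f(\sigma^-)&a_1\ge1,\\0&a_1=0,\end{cases}\\
(T_if)(\sigma)=(q-c)f(\sigma)+c\,f(s_i\sigma),\qquad\text{where } c=c_{i+1,i}(\xx(\sigma)).
\end{gather*}
Say that car $j'$ \emph{sits on} car $j$ if it is in the next row and on the next diagonal. This is equivalent to $x_{j'}(\sigma)=qx_j(\sigma)$. So $c=0$ exactly when $i+1$ sits on $i$, and in that case $\sigma\notin\PF_n$. By ($*$), if exactly one of $\sigma$ and $s_i\sigma$ is a parking function, then $i+1$ sits on $i$ in the other one.

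(1) By these remarks, the elements of $V$ that vanish on all placements outside $\PF_n$ form a stable subspace. It contains $1$, since every placement with $a=0$ is a parking function.

(2) By (1), $\II$ consists of the elements of $V$ vanishing on all placements. So it is stable. Distinct placements have distinct points $\xx(\sigma)$, and $V$ is an $F[\xx]$-module. For surjectivity it therefore suffices to show that $E_a(\sigma)\ne0$ for every parking function $\sigma=(w,a)$.

We induct on $|a|+\ell(a)$, the case $a=0$ being clear. If $a_1\ge1$, pass to $\sigma^-$. If $a_i<a_{i+1}$, then $E_a=T_iE_{s_ia}$, and $E_{s_ia}(\sigma)=0$ by \eqref{triangular}. So $E_a(\sigma)=c\,E_{s_ia}(s_i\sigma)$, and $c\ne0$ because $\sigma\in\PF_n$. In $s_i\sigma$, car $i+1$ is on a lower diagonal than car $i$, so it does not sit on $i$. Thus $s_i\sigma\in\PF_n$, and the induction applies.

(3) The value $G_{m,u}(\sigma)$ is zero unless $\yy^a=y_S$ for some $S\subseteq[m]$. In that case each $j\in S$ is on diagonal $1$, so it is not in the first row. Let $i$ be the car in the preceding row. Then $x_j=zx_i$ at $\xx(\sigma)$ if $i\in S$, and $x_j=qx_i$ if $i\notin S$. Either way, the summand of \eqref{G-def} indexed by $S$ and $j$ vanishes.

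Finally, let $f$ be invariant of positive $\yy$-degree, and let $\sigma\in\PF_n$ have positive area. Some car of $\sigma$ sits on another. Exchanging their names gives a placement $\sigma'\notin\PF_n$, so $f(\sigma)=f(\sigma')=0$ by (1).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{basis} and \ref{orbit}]
First let $F=\QQ(p,q)$. The space $\II$ is stable and graded by $\yy$-degree, and the operators $x_i,T_i,\Phi$ are bihomogeneous. So $\TT$ is stable. It contains each $G_{m,u}$ by Lemma~\ref{evaluation}(3). It also contains every symmetric polynomial $f(\xx)$ that is homogeneous of positive degree, because $f(\xx)-f(z,z^2,\dots,z^n)\in\II$. Thus $I\subseteq\TT$. By \eqref{span} and Lemmas~\ref{count} and \ref{evaluation}(2),
\[
|\PF_n|=|\BB_n|\ \ge\ \dim V/I\ \ge\ \dim V/\TT=\dim V/\II=|\PF_n| .
\]
Hence $I=\TT$ and $\BB_n$ is a basis. This proves Theorem~\ref{orbit}.

Next let $F$ be the ring $A:=\ZZ[q,p^{\pm1},1/[n]!_{pq}]$. The set $\BB_n$ spans $V/I$ by \eqref{span}, and it becomes independent over the fraction field. So it is a basis over $A$. Any $F$ as in Theorem~\ref{basis} is an $A$-algebra. By Proposition~\ref{free} and Definition~\ref{main-def}, forming $V$ and $V/I$ commutes with this base change. This proves Theorem~\ref{basis}.
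\end{proof}

\begin{proof}[Proof of Theorem~\ref{invariants}]
Let $I'$ be the stable submodule generated by the invariant bihomogeneous elements of nonzero bidegree. It contains the $e_d(\xx)$ and the $G_{n,u}[X^d]$. Since $q$ is a unit, \eqref{recursion} shows that it contains every $G_{m,u}[X^d]$, by induction on $u$ and then descending induction on $m$. So $I\subseteq I'$.

For the converse, put $\Sigma:=\sum_{w\in\symm_n}T_w$, and let $f\in V$ be bihomogeneous of nonzero bidegree. Then $\Sigma f$ is invariant. Over $\QQ(p,q)$ it lies in $\TT=I$, by Lemma~\ref{evaluation}(3) and the preceding proof. Since $V/I$ is free over $A$, we have $\Sigma f\in I$ over $A$, and hence over $F$. If $f$ is itself invariant, then $\Sigma f=[n]!_q\,f$, so $f\in I$.

When $p=q=1$, the stable submodules of $V=F[\xx,\yy]$ are the $\symm_n$-stable ideals. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{frobenius}]
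Fix a composition $\gamma$. Over the domain $A[1/[n]!_q]$, each bigraded piece of $\epsilon_\gamma(V/I)$ is a direct summand of a free module of finite rank. So the bigraded Hilbert series $h_\gamma$ of $\epsilon_\gamma DR_n^{(p,q)}$ is the same for all fields and parameters allowed in the theorem.

Call a placement \emph{sorted} if the pairs $(a_i,w^{-1}(i))$ increase as $i$ runs through each block of $\gamma$. The coefficient of $M_\gamma$ in $\mathrm{Sh}_n$ is
\[
k_\gamma:=\sum_{\sigma\in\PF_n\text{ sorted}}t_1^{\dinv(\sigma)}t_2^{\area(\sigma)} .
\]
We show that $h_\gamma\le k_\gamma$ at $t_1=t_2=1$, and that $h_\gamma\ge k_\gamma$ coefficientwise. Together these give $h_\gamma=k_\gamma$.

For the first inequality, work over $\QQ(p,q)$. By Theorem~\ref{orbit}, $V/I$ is the associated graded module of $V/\II$, so $\dim\epsilon_\gamma(V/I)=\dim\epsilon_\gamma(V/\II)$. Elements of $\epsilon_\gamma V$ are $\symm_\gamma$-invariant, and every $\symm_\gamma$-orbit of placements contains a sorted one. By Lemma~\ref{evaluation}(1), an element of $\epsilon_\gamma(V/\II)$ is therefore determined by its values on the sorted parking functions.

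For the second inequality, work over $\QQ$ with $p=q=1$, so that $\xi=\xx$ and $E_a=\yy^a$. The direct sum $\bigoplus_aB_a\yy^a$ surjects onto the associated graded module of $V/I$ for the length filtration. By Lemma~\ref{box} and Theorem~\ref{basis}, this map is an isomorphism.

Let $a$ be weakly increasing on each block of $\gamma$, and let $K=\symm_{m_1}\times\symm_{m_2}\times\cdots$ be its stabilizer in $\symm_\gamma$. Then $a$ is the unique longest vector in its $\symm_\gamma$-orbit. So for $f\in\QQ[\xx]^K$, the orbit sum of $f\yy^a$ is an invariant that equals $f\yy^a$ plus shorter terms.

Each orbit $\{i,\dots,i+m-1\}$ of $K$ consists of cars with consecutive positions. By ($*$), the sets $U_i(a)$ and $N_i(a)$ are $K$-stable, and $N_{i+d}(a)=N_i(a)\cup\{i,\dots,i+d-1\}$ for $d<m$. By \eqref{move}, the $m$ relations of $B_a$ indexed by this orbit generate the same ideal as the $K$-invariant polynomials $\Theta_{U_i(a),N_i(a)}[X^d]$ for $0\le d<m$. These have degrees $|N_{i+d}(a)|$.

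If $B_a\neq0$, the resulting $n$ invariants form a homogeneous system of parameters of the polynomial ring $\QQ[\xx]^K$, because $B_a$ is finite-dimensional. Hence $B_a^K$ has Hilbert series
\begin{equation}\label{binomials}
\frac{\prod_i[\,|N_i(a)|\,]_{t_1}}{[m_1]!_{t_1}[m_2]!_{t_1}\cdots}.
\end{equation}
This also holds when $B_a=0$, since then some $N_i(a)$ is empty. Orbit sums formed from bases of the spaces $B_a^K$ are linearly independent in $V/I$, by their longest terms. So $h_\gamma$ is coefficientwise at least the sum, over these $a$, of $t_2^{|a|}$ times \eqref{binomials}.

It remains to identify this sum with $k_\gamma$. By ($*$), the group $K$ acts freely on the parking functions $(w,a)$, and each orbit contains exactly one sorted element. The dinv of any element equals that of the sorted one plus the number of inversions of $w$ within the orbits of $K$ on $[n]$. By Lemma~\ref{count}, \eqref{binomials} is therefore the dinv generating function of the sorted parking functions with diagonal vector $a$. Summing over $a$ gives $h_\gamma\ge k_\gamma$.
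\end{proof}

\end{document}
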